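\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\L{\mathcal{L}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\cl{c_{\rm lin}}
\def\pf{\noindent{\bf Proof. }}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{hyp}{Hypothesis}

\title{Traveling fronts in space-time random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
We study the equation $\partial_tu-\Delta u=f(t,x,u)$, where the monostable reaction $f$ is random in both $t$ and $x$, with a finite range of dependence. No KPP or smallness condition is imposed. In dimension one, we prove that almost surely a traveling front of speed $c$ exists if and only if $c\geq c^*$, where $c^*$ is the deterministic spreading speed. For $c>c^*$, the fronts have a stationary profile with an exact exponential tail, and they are unique up to their phase under a KPP-type condition. In any dimension, we obtain a half-line of speeds in each direction when the shape function of the linearized equation is differentiable. We prove this differentiability for all our media in dimension one, and for Poissonian and renovating media in every dimension.

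\section{Introduction and preliminaries}

\subsection{Introduction}

We are interested in the entire solutions of
\begin{equation}\label{eq}
\partial_tu-\Delta u=f(t,x,u),\qquad (t,x)\in\R\times\R^N,
\end{equation}
where $f$ vanishes at $u=0$ and $u=1$, is positive in between, and depends randomly on both $t$ and $x$.

When $f=f(u)$, the speeds of the planar fronts form a half-line $[c^*,+\infty)$, and localized data spread with speed $c^*$ \cite{KPP,AW}. A central question about heterogeneous equations is how far this picture persists. It holds in space periodic media \cite{BH02,W}. In space-time periodic media, following Weinberger \cite{W} and Nolen, Rudd and Xin \cite{NRX}, Nadin \cite{N09} constructed pulsating fronts for all $c\geq c^*$ in the KPP case, and for all large $c$ in general. He left open whether the speeds always fill a half-line. Fang, Yu and Zhao \cite{FYZ} proved this in dimension one.

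Beyond periodicity, monostable fronts have been obtained when only one of the two variables is disordered. General dependence on $t$, in a medium that is homogeneous or periodic in $x$, is treated in \cite{NR12,NR15}. Time independent media on the line are treated in \cite{Z,NR17,N15}; there, fronts of bounded width may fail to exist \cite{NRRZ}. Random fronts for bistable and ignition reactions appear in \cite{Shen,NoRy}. For media that are random in both variables, the spreading speed is known in the KPP case \cite{NX,ZZ}. To our knowledge, no monostable front has been constructed in such media, even for KPP reactions.

\subsection{Notion of fronts in space-time random media}

We write $z=(t,x)$, $z'=(t',x')$, and so on.

\begin{defi}\label{deffront}
A traveling front of speed $c$ in the direction $e\in\mathbb S^{N-1}$ is an entire solution $0<u<1$ of (\ref{eq}) such that, for every $\eps>0$, there is $B$ with
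\[
u\leq\eps\ \hbox{ where } x\cdot e-ct>\eps|z|+B,\qquad
u\geq1-\eps\ \hbox{ where } x\cdot e-ct<-\eps|z|-B.
\]
\end{defi}

Equivalently, $u(Rz)\to\one_{\{x\cdot e<ct\}}$ as $R\to+\infty$, locally uniformly off the hyperplane $x\cdot e=ct$. When $N=1$ we take $e=1$.

Unlike the transition fronts of \cite{BH12}, these fronts need not have a uniformly bounded width. Unbounded widths already occur in time independent random and almost periodic media \cite{CDS,LXZZ}. The substitute for bounded width is a profile that is stationary in law, and Theorem \ref{thmprofile} provides one.

\subsection{Framework}

Two obstacles have to be overcome.

The first is linear. The constructions of \cite{N09,Z} start from a positive entire solution of the linearized equation with a prescribed decay rate. Here there is no eigenvalue problem to provide it. Such solutions correspond to stationary solutions of a randomly forced Burgers equation. These exist for every mean when the forcing is shear invariant \cite{BL,DGR}; see \cite{DDGLR,JR} for the difficulty without this invariance. To reach every decay rate, one has to exclude corners of the shape function.

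Bakhtin and Dow \cite{BD} excluded corners for variational problems in Poissonian media. For planar lattice models with independent weights, this was done very recently in \cite{OAI} (first-passage percolation with Gamma weights) and \cite{JRS} (last-passage percolation). These results do not cover our equation. In Section \ref{secdiff} we give a self-contained proof for $N=1$ that uses only the finite range of dependence.

The second obstacle is nonlinear. Without the KPP condition, the linear solution is not a supersolution, and the nonlinear part of the solution could run ahead of it. Proposition \ref{upper} excludes this at every speed above the minimal one.

\subsection{Hypotheses}

The following two hypotheses are assumed throughout. The constants $K\geq m>0$ are fixed.

\begin{hyp}
The reaction belongs to the set $\Omega$ of functions $f:\R^{1+N}\times[0,1]\to\R$ such that $f$ and $\partial_uf$ are $K$-Lipschitz, $f(z,0)=f(z,1)=0$ and $f(z,u)\geq mu(1-u)$.
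\end{hyp}

The set $\Omega$ is compact for locally uniform convergence. With $\mu(z)=\partial_uf(z,0)$, we have
\[
m\leq\mu\leq K,\qquad |f-\mu u|\leq Ku^2,\qquad \partial_uf\leq0\ \hbox{ for } u\geq1-m/K.
\]

\begin{hyp}
The law $\P$ of $f$ is invariant under the translations $\tau_kf=f(\cdot+k,\cdot)$, $k\in\Z^{1+N}$. There is $d$ such that the restrictions of $f$ to two subsets of $\R^{1+N}$ at distance at least $d$ are independent.
\end{hyp}

After a parabolic rescaling by an integer factor, we may assume that $d=1$.

\subsection{Examples}\label{examples}

The hypotheses cover periodic reactions. They also cover the random checkerboards $f=\sum_k\varphi(z-k)f_k(u)$, where the $\varphi(\cdot-k)$ form a smooth compactly supported partition of unity and the $f_k$ are i.i.d.

We single out two further classes, defined by conditions on $\mu$ only. In both, $\mu_0>0$ is a constant and the $\varphi_i\geq0$ are i.i.d.\ random functions that are uniformly bounded in $C^2$.
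\begin{itemize}
\item {\it Poissonian media:} $\mu(z)=\mu_0+\sup_i\varphi_i(z-z_i)$. Here $(z_i)$ is an independent homogeneous Poisson process in $\R^{1+N}$, and the $\varphi_i$ are supported in a fixed ball.
\item {\it Renovating media:} $\mu(z)=\mu_0+\sum_{i\in\Z}\varphi_i(t-i,x)$. Here $\varphi_i$ vanishes for $t\notin[0,1]$, and its law is invariant under all translations in $x$.
\end{itemize}

\subsection{The associated linear problem}

Let $\L=\partial_t-\Delta-\mu$, and let $G(z,z')$, $t<t'$, be its fundamental solution with pole $z$. By Lemma \ref{shape} below (compare \cite{KV,NX}), the {\it shape function}
\[
\Lambda(v)=\lim_{t\to+\infty}t^{-1}\log G(0,(t,tv))
\]
exists almost surely, and it is deterministic and concave. It satisfies $m\leq\Lambda(v)+|v|^2/4\leq K$. We write $\Lambda(z)=t\Lambda(x/t)$ for $t>0$, and we set
\[
H(p)=\max_v\,(p\cdot v+\Lambda(v)),\qquad \ell_p(z)=H(p)t-p\cdot x,
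\]
so that $\Lambda\leq\ell_p$. The linear speed is
\[
\cl(e)=\min_{\lambda>0}\frac{H(\lambda e)}{\lambda}=\sup\{v\cdot e:\ \Lambda(v)>0\}\in[2\sqrt m,2\sqrt K],
\]
where the second equality is Lagrange duality. For $c>\cl(e)$, let $\lambda_c$ be the smallest positive root of $H(\lambda e)=c\lambda$. By convexity, $H(\beta e)<c\beta$ for all $\beta>\lambda_c$ close to $\lambda_c$.

Throughout, $o(r)$ denotes a quantity whose absolute value is at most $\eps r+C_\eps$ for every $\eps>0$. The constant $C_\eps$ may depend on the realization of the medium and on fixed parameters, but not on the variable points.

\section{Statement of the main results}

\subsection{The set of speeds in dimension one}

\begin{thm}\label{thmmain}
Let $N=1$. There is a deterministic $c^*\geq\cl$ such that, almost surely, the following holds.

1) A traveling front of speed $c$ exists if and only if $c\geq c^*$.

2) Let $0\leq u_0\leq1$ be continuous, not identically zero, and zero for large $x$. Then the solution with datum $u_0$ satisfies, as $t\to+\infty$,
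\[
\inf_{0\leq x\leq ct}u(t,x)\to1\ \hbox{ if } 0\leq c<c^*,\qquad
\sup_{x\geq ct}u(t,x)\to0\ \hbox{ if } c>c^*.
\]
If $f\leq\mu u$ almost surely, then $c^*=\cl$.
\end{thm}

The inequality $c^*\geq\cl$ can be strict. For $f=\mu(z)u(1-u)(1+au)$, the speed $\cl$ does not depend on $a$, while comparison with a homogeneous equation shows that $c^*\to+\infty$ as $a\to+\infty$.

\subsection{Profile and uniqueness of the fronts}

\begin{thm}\label{thmprofile}
Let $N=1$ and $c>c^*$. There exist a phase $\vartheta(z;f)$ and a profile $\phi(r,z;f)$, both measurable, such that almost surely the following holds.

1) For every $b\in\R$, the function $u_b(z)=\phi(\vartheta(z)-b,z)$ is a traveling front of speed $c$.

2) One has $\vartheta(z)=x-ct+o(|z|)$ and, for all $k\in\Z^2$,
\[
\vartheta(z+k;f)=\vartheta(k;f)+\vartheta(z;\tau_kf),\qquad \phi(r,z+k;f)=\phi(r,z;\tau_kf).
\]

3) The profile is nonincreasing in $r$, $\phi(-\infty,z)=1$, and $\phi(r,z)\sim e^{-\lambda_cr}$ as $r\to+\infty$.

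4) If $\partial_uf\leq\mu$, in particular if $f/u$ is nonincreasing in $u$, then every traveling front of speed $c$ is one of the $u_b$.
\end{thm}

In a periodic medium, 2) says that $\phi$ and $\vartheta-(x-ct)$ are periodic in $z$. The $u_b$ are then pulsating fronts as in \cite{N09}.

\subsection{Fronts in any dimension}

\begin{thm}\label{thmN}
Let $N\geq1$ and assume that $\Lambda$ is differentiable. For every direction $e$, there is a deterministic $c^*(e)\in[\cl(e),2\sqrt K]$ with the following properties.

1) For every $c>c^*(e)$, almost surely there is a traveling front of speed $c$ in the direction $e$.

2) Almost surely, there is no such front with a speed less than $c^*(e)$.

If $f\leq\mu u$ almost surely, then $c^*(e)=\cl(e)$.
\end{thm}

\begin{thm}\label{thmdiff}
The function $\Lambda$ is differentiable if $N=1$. It is differentiable in every dimension for Poissonian and renovating media.
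\end{thm}

We do not prove uniqueness at the speed $c^*$, nor without the condition $\partial_uf\leq\mu$. For $N\geq2$, we do not treat the speed $c^*(e)$ itself, nor the differentiability of $\Lambda$ for general media.

\section{Preliminaries}

\subsection{Deterministic estimates}

Let $g$ be the heat kernel. By the Feynman--Kac formula, $G(z,z')$ is $g(z'-z)$ times the mean of $\exp\int_t^{t'}\mu(s,\gamma_s)\,ds$ over the Brownian bridges $\gamma$ from $z$ to $z'$. We may therefore speak of the {\it weight} of a set of paths. Moreover,
\begin{equation}\label{gauss}
e^{m(t'-t)}g(z'-z)\leq G(z,z')\leq e^{K(t'-t)}g(z'-z).
\end{equation}

Nonnegative solutions of linear equations with bounded potential are represented by the fundamental solution from any earlier time \cite{Ar}. Let $u\geq0$ solve (\ref{eq}) or $\L u=0$ from time $t-1$ on. Comparing $u$ with the heat evolution of $u(t-1,\cdot)$ gives the Harnack inequality
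\begin{equation}\label{harnack}
u(t+s,y)\geq e^{-K}(1+s)^{-N/2}e^{-|y-x|^2/4s}\,u(t,x),\qquad s>0.
\end{equation}
It applies to $G$ in its second variable and, with time reversed, in its first.

When $N=1$, the fundamental solution for any bounded potential is totally positive, as one sees by exchanging two paths at their first crossing \cite{KM}. We use this in the following form.
\begin{itemize}
\item[(TP)] Let $w_1,w_2$ be positive solutions of the same linear equation. If the datum of $w_1$ is supported to the right of some point, and that of $w_2$ to its left, then $w_1/w_2$ is nondecreasing in $x$.
\end{itemize}

\begin{lem}\label{hair}
There are constants $C_0$ and $C_\eps$ with the following property. If $0<u\leq1$ solves (\ref{eq}) from time $t-1$ on, then $u(t+s,y)\geq1-\eps$ whenever $|y-x|\leq2$ and $s\geq C_0|\log u(t,x)|+C_\eps$.
\end{lem}

\pf Let $\varphi$, with $\max\varphi=1$, be the principal Dirichlet eigenfunction of the ball centered at $x$ whose eigenvalue is $m/4$. By (\ref{harnack}), $u(t+1,\cdot)\geq C^{-1}u(t,x)\varphi$. Multiples of $e^{mt/4}\varphi$ are subsolutions while they stay below $1/2$. Hence $u\geq\varphi/2$ at some time before $t+C_0|\log u(t,x)|+C$. Finally, the solution with reaction $mu(1-u)$ and datum $\varphi/2$ tends to $1$ locally uniformly \cite{AW}. $\Box$

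\subsection{The shape function}

Let $I=\{0\}\times[0,1)^N$. For lattice points $z,z'$ with $t<t'$, set
\[
F(z,z')=\log\inf_{a,a'\in I}G(z+a,z'+a').
\]
Then $F(z,z'')\geq F(z,z')+F(z',z'')$.

\begin{lem}\label{shape}
1) Let $\Phi$ depend on $\mu$ in a time interval of length $n\geq1$, and satisfy $|\Phi(\mu)-\Phi(\mu')|\leq\int\sup_x|\mu-\mu'|\,dt$ for bounded potentials $\mu,\mu'$. Then
\[
\P(|\Phi-\E\Phi|\geq r)\leq2e^{-r^2/Cn}.
\]
This applies to $F$, and to the logarithm of the weight of any set of paths.

2) One has $\E F(0,z)\leq\Lambda(z)$. Moreover, $\E F(0,z)=\Lambda(z)+o(t)$ in every cone $|x|\leq Vt$.

3) Almost surely, for every $V$ and for all real points with $t'-t\geq1$ and $|x'-x|\leq V(t'-t)$,
\[
\log G(z,z')=\Lambda(z'-z)+o(|z|+|z'|).
\]
\end{lem}

\pf 1) We use a martingale argument as in \cite{ACS}. Let $\mathcal F_j$ be generated by the medium up to time $j$. Let $\Phi_j$ be computed with $\mu$ replaced by $0$ for $j<t<j+2$. Then $|\Phi-\Phi_j|\leq2K$, and $\E[\Phi_j|\mathcal F_{j+1}]=\E[\Phi_j|\mathcal F_j]$ by independence. The martingale $\E[\Phi|\mathcal F_j]$ thus has at most $n+3$ nonzero increments, each bounded by $4K$. Azuma's inequality concludes.

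2) By superadditivity, $\lim\E F(0,nz)/n$ exists and is at least $\E F(0,z)$. The limit is superadditive and homogeneous, and it is locally bounded by (\ref{gauss}). It therefore extends to a concave homogeneous function $\Lambda$ on $\{t>0\}$.

Given $\eps$, every large $z$ in the cone can be written $n\zeta+z'$, with $\zeta$ in a fixed finite set, $\eps t\leq t'\leq2\eps t$ and $|x'|\leq(V+2)t'$. By (\ref{gauss}), this gives $\E F(0,z)\geq\Lambda(z)-C\eps t$.

3) By 1) and the Borel--Cantelli lemma, $|F-\E F|\leq(|z|+|z'|)^{2/3}$ for all but finitely many lattice pairs. We pass to real points by (\ref{harnack}), or by (\ref{gauss}) when $t'-t$ is bounded. $\Box$

\bigskip

We always discard the null set on which 3) fails.

\subsection{Two large scale estimates}

\begin{lem}\label{duhamel}
Let $\chi(z)=x\cdot e-ct$, and let $\beta>0$ and $\eta\geq0$ satisfy $H(\beta e)+\eta<c\beta$. There is $\sigma>0$ such that, uniformly over $t'<t$ and over the functions $\Gamma$ for which $\Gamma-\chi$ is $\sigma$-Lipschitz,
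\[
\int e^{\eta(t-t')}G(z',z)\,e^{-\beta\Gamma(z')+o(|z'|)}\,dx'\leq e^{-\sigma(t-t')-\beta\Gamma(z)+o(|z|)}.
\]
\end{lem}

\pf For $t-t'\leq1$, this follows from (\ref{gauss}). Let $t-t'\geq1$. Lemma \ref{shape} inside a large cone, and (\ref{gauss}) outside it, give
\[
\log G(z',z)\leq\ell_p(z-z')+o(|z|+|z'|)
\]
for each $p$. We use this for the $2N$ vectors $p=\beta e\pm\rho e_i$, with $\rho$ small. For some $\sigma_0>0$ we get
\[
e^{\eta(t-t')+\beta\chi(z-z')}G(z',z)\leq e^{-\sigma_0|z-z'|+o(|z|+|z'|)}.
\]
Since $|z'|\leq|z|+|z-z'|$, the choice $\sigma=\sigma_0/(\beta+3)$ works. $\Box$

\begin{lem}\label{growth}
Let $R\to+\infty$ along a sequence, and let $z_R/R\to z$. Let $0<u_R\leq1$ solve (\ref{eq}) from time $t_R-1$ on, with $\liminf R^{-1}\log u_R(z_R)\geq a$. Then $u_R(R\,\cdot)\to1$ locally uniformly in the open set
\[
\{z':\ t'>t,\ a+\Lambda(z'-z)>0\}.
\]
\end{lem}

\pf Suppose that a solution $u$ is at least $\alpha$ on a unit cube $Q$ at time $t_0$, with $\alpha\leq e^{-Ks}$. Let $w$ solve $\L w=0$ with datum $\alpha\one_Q$. Since $w\leq\alpha e^{K(t-t_0)}$, the function $w\exp(-\alpha e^{K(t-t_0)})$ is a subsolution of (\ref{eq}) up to time $t_0+s$. Hence $u\geq e^{-1}w$ at that time.

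Let $z'_R/R\to z'$, with $z'$ in the open set. Since $a\leq0$, we have $\Lambda(z'-z)>0$. Cut the segment from $z_R+(1,0)$ to $z'_R$ into $k$ equal pieces, and set $\rho=(t'-t)/k$. We start with (\ref{harnack}), and apply the previous bound and Lemma \ref{shape} on each piece. This gives $u_R\geq e^{Ra_j-o(R)}$ on a unit cube around the $j$-th point, where
\[
a_0=a,\qquad a_{j+1}=\min(a_j,-K\rho)+\Lambda(z'-z)/k.
\]
Thus $a_k\geq-K\rho$. As $k$ is arbitrary, $R^{-1}\log u_R(z'_R)\to0$. We apply this to $z'_R-(sR,0)$ with $s>0$ small, and conclude by Lemma \ref{hair}. $\Box$

\section{Differentiability of the shape function}\label{secdiff}

This section proves Theorem \ref{thmdiff}. Until its last subsection, we assume that $N=1$ and that $\Lambda$ has a corner at $v_0$.

Set $\xi(z)=x-v_0t$. There are a linear form $\ell$ and a number $\kappa>0$ such that $\ell-\kappa\xi$ and $\ell+\kappa\xi$ are the right and left tangents of $\Lambda$ at $(1,v_0)$. In particular, $\Lambda\leq\ell-\kappa|\xi|$.

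For an interval $J$, let $G_J$ be the Dirichlet kernel of the strip $\{\xi\in J\}$. For integers $t<t'$, set
\[
Z_J(t,t')=\iint G_J(z,z')\,e^{-\ell(z'-z)}\,dx\,dx'.
\]
Define $\widehat Z_J(t,t')\geq Z_J(t,t')$ in the same way, with the extra factor $e^{\kappa|\xi(z'-z)|}$. Both quantities equal $|J|$ if $t=t'$. Since $Ge^{-\ell}$ is bounded over one time step,
\begin{equation}\label{cut}
Z_J(t,t')\leq C\,Z_J(t,s)\,Z_J(s+1,t'),\qquad t\leq s<t'.
\end{equation}

We will estimate in two incompatible ways the time that $\log Z_{[-W,W]}$ needs to fall by a multiple of $W$.

\subsection{No gain inside a strip}

\begin{lem}\label{nogain}
For every $\eps>0$, with probability tending to $1$ as $W\to+\infty$,
\[
\sum_{t\geq0}\big(\widehat Z_{[-W,W]}(0,t)+\widehat Z_{[-W,W]}(-t,0)\big)\leq e^{\eps W}.
\]
\end{lem}

The idea is that a slow motion to the right costs almost nothing relative to the right tangent. If gains occurred, a path could visit independent strips one after the other and collect them.

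\bigskip

\pf The maps $x\mapsto-x$ and $z\mapsto-z$ preserve the hypotheses. It is therefore enough to treat the forward sum, with $e^{-\ell+\kappa|\xi|}$ replaced by $e^{-\ell^+}$, where $\ell^+=\ell-\kappa\xi$. For lattice points, set
\[
q_r(z,z')=e^{-\ell^+(z'-z)}\inf_{a,a'\in I}G_{\xi(z)+[-r,r]}(z+a,z'+a'),\qquad q_r(z,z)=1.
\]

{\it Step 1: a stopping rule.} Suppose that, along a sequence of $W$, the sum exceeds $e^{2\eps W}$ with probability at least $\delta_0>0$. Cut $[-W,W]$ into $k$ equal intervals. For one of them, $J'$, the paths starting in $J'$ contribute at least $e^{2\eps W}/k$ with probability at least $\delta_0/k$.

Choose a lattice point $z_0$ at time $-\lceil W/k\rceil$ with $\xi(z_0)\in J'$. Joining $z_0+I$ to $\{0\}\times J'$ costs at most a factor $e^{CW/k}$, with $C$ independent of $k$. Appending one last unit step costs a constant. We fix $k$ large and translate $z_0$ to the origin. With $\delta=\delta_0/2k$, we obtain
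\[
\P\Big(\sum_{z}q_{3W}(0,z)\geq e^{\eps W}\Big)\geq\delta,
\]
where the sum runs over $|\xi(z)|\leq3W$ and $1\leq t\leq L$, for some finite $L=L(W)$.

List these points by increasing time, and define successively
\[
p(z)=\min\Big(e^{-\eps W}q_{3W}(0,z),\ 1-\sum_{z'\ {\rm before}\ z}p(z')\Big).
\]
Give the remaining mass $p(0)$ to the origin. Then $p$ is a probability determined by the medium in $\{|\xi|\leq3W\}$. For $z\neq0$, the number $p(z)$ depends only on the medium up to time $t$. Moreover,
\begin{equation}\label{gain}
\E\sum_zp(z)\log\frac{q_{3W}(0,z)}{p(z)}\geq\delta\eps W.
\end{equation}

{\it Step 2: moving to a new strip.} Set $\eta=\delta\eps/22$. Since $\ell^+$ is the right tangent, there is a lattice vector $\zeta$ with $\xi(\zeta)>0$ and $\Lambda(\zeta)>\ell^+(\zeta)-\eta\xi(\zeta)$. Replacing $\zeta$ by a multiple, and then taking $r$ large, we get
\[
\E\log q_r(0,\zeta)\geq-\eta\,\xi(\zeta).
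\]
Neither $\zeta$ nor $r$ depends on $W$. Choose $n$ with $10W\leq n\xi(\zeta)\leq11W$, and set
\[
Y(z)=\sum_{j=0}^{n-1}\log q_r(z+j\zeta,z+(j+1)\zeta).
\]
The terms are bounded, and nonconsecutive terms are independent. So $\E Y\geq-11\eta W$ and ${\rm Var}\,Y\leq CW$.

For $z\neq0$, all terms of $Y(z)$ but the first are independent of $p(z)$. For $z=0$ we use the variance bound. Hence $\E\sum p(z)Y(z)\geq-11\eta W-C\sqrt W$. Together with (\ref{gain}), this gives, for large $W$,
\begin{equation}\label{stage}
\E\sum_zp(z)\log\frac{q_{3W}(0,z)e^{Y(z)}}{p(z)}\geq\frac{\delta\eps W}{3}.
\end{equation}

{\it Step 3: iteration.} Call {\it stage} the choice of $z$ according to $p$, followed by the move to $z+n\zeta$. Perform $j$ stages, each from the endpoint of the previous one. For a sequence of choices, let $\pi$ be the product of the probabilities $p$, and let $\Pi$ be the product of the factors $q_{3W}e^Y$.

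A stage started at $z_0$ increases $\xi$ by at least $7W$. Its probabilities depend on the medium in $\{\xi\leq\xi(z_0)+3W\}$. All its quantities depend only on the medium in $\{\xi\geq\xi(z_0)-3W-r\}$. Each stage is therefore independent of the probabilities of the earlier choices that lead to it. By Jensen's inequality and (\ref{stage}),
\[
\E\log\sum\Pi\geq\E\sum\pi\log(\Pi/\pi)\geq j\delta\eps W/3.
\]

On the other hand, let a sequence end at $z$, and fix any endpoints in $I$ and $z+I$. Then $\Pi e^{\ell^+(z)}$ is at most the weight of the paths that pass through the prescribed cells and stay in the prescribed strips.

A given path is compatible with at most $(CW)^j$ sequences. Indeed, in a stage started at $z_0$, the path first reaches the level $\xi(z_0)+4W$ during the move, which lasts at most $CW$. This leaves at most $CW$ values for the time of the chosen point. That time and the path determine the point.

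Hence $\sum\Pi\leq(CW)^j\sum_ze^{F(0,z)-\ell^+(z)}$, where the last sum runs over $|z|\leq C_Wj$. Since $\E F\leq\ell^+$, Lemma \ref{shape} gives
\[
\E\log\sum\Pi\leq j\log(CW)+C_W\sqrt{j\log j}.
\]
Letting $j\to+\infty$, we find $\delta\eps W/3\leq\log(CW)$. This is false for large $W$. $\Box$

\subsection{The lifetime of a strip}

Set $\theta=\kappa/4$. Let $T(W)$ be the least integer $T\geq1$ such that
\[
\P\big(Z_{[-W,W]}(0,T-1)\leq e^{-\theta W}\big)\geq1/2.
\]
It is finite for large $W$, because the series in Lemma \ref{nogain} converges with probability greater than $1/2$.

\begin{lem}\label{short}
One has $T(W)\leq CW^{11/10}$ along a sequence $W\to+\infty$.
\end{lem}

\pf Fix an integer $k$ such that $n=\lceil\log_2(200k)\rceil$ satisfies $4n\leq k^{1/10}$. It suffices to show that $T(kW)\leq4knT(W)$ for all large $W$. Set $L=nT(W)$.

By stationarity and monotonicity in $J$, Lemma \ref{nogain} holds from any integer time $s$ and for any $J$ with $|J|\leq2kW$, uniformly in $s$ and $J$.

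First let $|J|\leq W$. By (\ref{cut}), $Z_J(s,s+L-1)$ is at most $C^n$ times a product of $n$ independent factors. Each factor is at most $e^{-\theta W}$ with probability at least $1/2$. Each is also at most $e^{\eps W}$ with probability tending to $1$, for any $\eps>0$. Thus, for large $W$,
\begin{equation}\label{narrow}
\P\big(Z_J(s,s+L-1)>e^{-3\theta W/4}\big)\leq2^{1-n}.
\end{equation}

Now let $J=[-kW,kW]$. A path along which $\xi$ stays within $W/3$ of its initial value lies in one of $8k$ fixed strips of width less than $W$. For any other path, let $(s',s'+1]$ be the unit interval in which the deviation first reaches $W/3$. Over one time step, the kernel $Ge^{-\ell}$ restricted to the paths along which $\xi$ moves by at least $h$ is at most $Ce^{-\kappa h}$, by the reflection principle. These other paths therefore contribute at most
\[
Ce^{-\kappa W/3}\sum_{s'}\widehat Z_J(s,s')\,Z_J(s'+1,s+L-1).
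\]
By Lemma \ref{nogain}, this is at most $e^{-\theta W}$ with probability tending to $1$. Since $8k\,2^{1-n}<1/8$, we deduce from (\ref{narrow}) that, for large $W$,
\[
\P\big(Z_J(s,s+L-1)>e^{-2\theta W/3}\big)\leq1/8.
\]

Finally, use (\ref{cut}) to cut $Z_J(0,4kL-1)$ into $4k$ such factors. By Markov's inequality, with probability at least $3/4$, at least $2k$ of them are at most $e^{-2\theta W/3}$. With probability tending to $1$, none of them exceeds $e^{\theta W/10}$. Hence $Z_J(0,4kL-1)\leq e^{-\theta kW}$ with probability at least $1/2$. $\Box$

\begin{lem}\label{long}
One has $T(W)>W^{6/5}$ for all large $W$.
\end{lem}

\pf We first bound the nonrandom error, in the spirit of Alexander \cite{Al}. Let
\[
a_n=\max_x\big(\E F(0,(n,x))-\ell(n,x)\big).
\]
Then $a_n\leq0$ and $a_n/n\to0$. By (\ref{gauss}), the maximum is reached for $|x|\leq Cn$. For $|x|\leq2Cn$, at least half of $G(0,(2n,x))$ comes from paths with $|\gamma_n|\leq C'n$. Using (\ref{harnack}), we get
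\[
F(0,(2n,x))\leq C\log n+\max_{|y|\leq C'n+1}\big[F((-1,0),(n+1,y))+F((n-1,y),(2n+1,x))\big].
\]
By concentration, $a_{2n}\leq2a_{n+2}+C\sqrt{n\log n}$. So $b_n=a_{n+4}$ satisfies $b_{2n}\leq2b_n+C\sqrt{n\log n}$. Iterating, we find $b_n\geq-C\sqrt{n\log n}$. In particular, $a_n\geq-n^{2/3}$ for large $n$.

Take $n=\lfloor W^{9/10}\rfloor$, and let $\zeta=(n,x)$ realize $a_n$. Since $\E F\leq\ell-\kappa|\xi|$, we have $|\xi(\zeta)|\leq n^{2/3}/\kappa$. Let $T\leq W^{6/5}$ and $j=\lfloor(T-1)/n\rfloor$. Then $jn^{2/3}\leq2W^{9/10}$, so the points $0,\zeta,\dots,j\zeta$ lie in $\{|\xi|\leq W/4\}$.

Restricting the paths between two consecutive cells to $\{|\xi|\leq W\}$ costs at most a factor $2$, because $W^2/n\gg n$. The remaining time, which is less than $n$, costs at most $e^{Cn}$. Therefore
\[
\E\log Z_{[-W,W]}(0,T-1)\geq-CW^{9/10}.
\]
By concentration, $Z_{[-W,W]}(0,T-1)\leq e^{-\theta W}$ has probability at most $2e^{-W^{4/5}/C}<1/2$. $\Box$

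\bigskip

Lemmas \ref{short} and \ref{long} contradict each other. This proves Theorem \ref{thmdiff} for $N=1$.

\subsection{Poissonian and renovating media}

Here we use the shear method of \cite{BD}. Let $S_v(t,x)=(t,x+vt)$. Let $\mu^v$ be defined as in Section \ref{examples}, with $\varphi_i\circ S_v$ in place of $\varphi_i$. Then $\mu\circ S_v$ has the law of $\mu^v$. In the Poissonian case this holds because $S_v$ preserves volume. In the renovating case it holds because the layers can be translated separately.

With $\mathbf E$ denoting the mean over bridges from $(0,0)$ to $(n,0)$, we thus have
\[
\Lambda(v)+\frac{|v|^2}{4}=\lim_{n\to+\infty}\frac1n\,\E\log\mathbf E\exp\int_0^n\mu^v(s,\gamma_s)\,ds.
\]
The functions $v\mapsto\mu^v(z)+C|v|^2$ are convex for a fixed $C$. By H\"older's inequality, $\Lambda(v)+(C+1/4)|v|^2$ is convex. Since $\Lambda$ is also concave, it is differentiable. $\Box$

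\section{Positive solutions of the linearized equation}

From now on, $\Lambda$ is assumed to be differentiable. A {\it solution of slope $p$} is a positive entire solution of $\L\psi=0$ such that $\psi(0)=1$ and $\log\psi=\ell_p+o(|z|)$.

\subsection{Existence}

The averaging argument below follows the constructions of Busemann functions and correctors in \cite{DH,CS,JR}.

\begin{prop}\label{corrector}
For every $p$, there is a random pair $(f,\psi)$ such that $f$ has law $\P$, the function $\psi$ is almost surely a solution of slope $p$, and $\E\log\psi(z)=\ell_p(z)$ at lattice points.
\end{prop}

\pf Let $\Psi=e^{-p\cdot x}$ for $t\leq0$, and let $\L\Psi=0$ for $t>0$. At lattice points with $t=n\geq0$, we have $\E\log\Psi(n,x)=\alpha_n-p\cdot x$. By Lemma \ref{shape} and (\ref{gauss}), $\alpha_n/n\to H(p)$.

The lattice acts on pairs $(f,h)$ by
\[
\Theta_k(f,h)=\big(\tau_kf,\ h(\cdot+k)-h(k)\big).
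\]
Let $\nu_n$ be the law of $\Theta_{(j,0)}(f,\log\Psi)$, with $j$ independent and uniform in $\{n,\dots,2n-1\}$. Under $\nu_n$, the mean of $h(z)$ tends to $\ell_p(z)$ at lattice points, because the sum over $j$ telescopes.

For each integer $i\geq1$, (\ref{harnack}) bounds $h(i,0)$ from below and $h(-i,0)$ from above. Both are therefore tight. They control $h$ on compact subsets of $\{|t|<i\}$, again by (\ref{harnack}). Parabolic estimates show that $(\nu_n)$ is tight for locally uniform convergence.

Any limit $\nu$ is $\Theta$-invariant and has first marginal $\P$. Under $\nu$, the function $\psi=e^h$ is an entire solution. At lattice points with $t\geq1$, $h(z)$ is bounded below, so Fatou's lemma gives $\E h(z)\leq\ell_p(z)$. By the cocycle property, $h$ is integrable at every lattice point.

By the ergodic theorem, $h(nz)/n$ converges almost surely and in $L^1$ to a limit $\ell(z)$. This limit is invariant under every $\Theta_k$, since
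\[
h(nz)\circ\Theta_k-h(nz)=h(k)\circ\Theta_{nz}-h(k)
\]
is bounded in $L^1$. Hence $\ell(z)$ is the conditional expectation of $h(z)$ given the invariant events, and $\ell$ is a random linear form.

Given $\eps$, every large real point $z$ has lattice points $z^\pm$ within $\eps|z|/2$ of $z\pm(\eps|z|,0)$ that are multiples of finitely many fixed vectors. By (\ref{harnack}),
\[
h(z^-)-C\eps|z|\leq h(z)\leq h(z^+)+C\eps|z|.
\]
Thus $h=\ell+o(|z|)$.

It remains to identify $\ell$. Since $\psi(z)\geq e^{F(0,z)}\inf_I\psi$, we have $\ell\geq\Lambda$. Let $v$ realize the maximum defining $H(p)$. By interpolation between lattice points,
\[
\E\ell(1,v)\leq\ell_p(1,v)=\Lambda(v).
\]
So $\ell$ touches $\Lambda$ at $(1,v)$ almost surely. Differentiability forces $\ell=\ell_p$. Finally, $\E h(z)=\E\ell(z)=\ell_p(z)$. $\Box$

\subsection{Ordering and uniqueness in dimension one}

\begin{prop}\label{linear1d}
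Let $N=1$.

1) Almost surely, there is a solution of slope $\lambda$ for every $\lambda\in\R$.

2) For each $\lambda$, almost surely there is only one positive entire solution such that $\psi(0)=1$ and $\log\psi\leq\ell_\lambda+o(|z|)$. It is a measurable function of $f$.
\end{prop}

\pf We first prove an ordering property. Let $\lambda_1<\lambda_2$, and let $\psi_1,\psi_2$ be positive entire solutions with $\log\psi_i\leq\ell_{\lambda_i}+o(|z|)$. We claim that $\psi_1/\psi_2$ is nondecreasing in $x$.

Fix $z$ and write $\psi_i(z)=\int G((-n,y),z)\psi_i(-n,y)\,dy$. At $y=-nv$, the integrand is at most
\[
\exp\big(n[\Lambda(v)+\lambda_iv-H(\lambda_i)]+o(n)\big)
\]
for bounded $v$, and large $v$ are negligible by (\ref{gauss}). The bracket is nonpositive, and it vanishes on a compact interval. By differentiability, the interval for $\lambda_1$ lies strictly to the left of the one for $\lambda_2$. Choose $\bar v$ between them. As $n\to+\infty$, $\psi_1$ is the limit of the integrals over $y>-n\bar v$, and $\psi_2$ is the limit of those over $y<-n\bar v$. The claim follows from (TP).

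1) Almost surely, there are solutions $\psi^q$ of all rational slopes $q$. Let $q_j\to\lambda$, and take rationals $q'<\lambda<q''$. For large $j$, ordering gives $\psi^{q_j}\leq\psi^{q'}+\psi^{q''}$ at time $0$, hence for $t\geq0$. By (\ref{harnack}), a subsequence converges to a positive entire solution $\psi$.

The quotient $\psi(t,x)/\psi(t,0)$ lies between the corresponding quotients for $\psi^{q'}$ and $\psi^{q''}$, for all such $q',q''$. Hence
\[
\log\psi(t,x)=\log\psi(t,0)-\lambda x+o(|z|).
\]
The representation formula between the times $0$ and $t$, together with Lemma \ref{shape}, then gives $\log\psi(t,0)=H(\lambda)t+o(|t|)$.

2) Let $\psi_j^\pm$ be given by Proposition \ref{corrector} for the slopes $\lambda\pm1/j$. We realize them with the same $f$, conditionally independently. The function $d_j=\log(\psi_j^-/\psi_j^+)$ is nondecreasing in $x$. Its oscillation on $\{n\}\times[-k,k]$ has mean $4k/j$. Almost surely, this oscillation therefore has lower limit $0$ as $j\to+\infty$, for all integers $n$ and $k\geq1$.

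If $\psi$ and $\tilde\psi$ are as in 2), ordering gives $|\partial_x\log(\psi/\tilde\psi)|\leq\partial_xd_j$. So they are proportional at every integer time, and hence equal. In particular, the conditional law of $\psi$ given $f$ in Proposition \ref{corrector} is a Dirac mass, which gives measurability. $\Box$

\section{Construction of the fronts}

This section proves Theorem \ref{thmN}. The direction $e$ is fixed.

\subsection{Barriers and the minimal speed}

\begin{defi}\label{barrier}
A number $c_0$ is a barrier speed for $f$ if the following holds for all $M,\tau>0$, provided that $R$ is a large enough power of $2$. For every $|z_1|\leq MR$, there is a supersolution $0\leq U\leq1$ of (\ref{eq}) on $\{t\geq t_1-R\}$ such that $U(z_1)\leq\tau$ and
\[
U\geq1-\tau\quad\hbox{on}\quad z_1+\{-R\leq t\leq0,\ |x|\leq R,\ x\cdot e\leq c_0t-\tau R\}.
\]
\end{defi}

We allow supersolutions of the form $\min(1,V)$. Define
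\[
c^*(e)=\inf\{c_0\geq\cl(e):\ c_0\hbox{ is almost surely a barrier speed}\}.
\]
The translates of $\min(1,e^{-\sqrt K(x\cdot e-2\sqrt Kt)})$ show that $c^*(e)\leq2\sqrt K$.

Suppose that $f\leq\mu u$ and $c_0>\cl(e)$. If $\psi$ has slope $\lambda_{c_0}e$, then the functions $\min(1,\alpha\psi)$, $\alpha>0$, are barriers. In this case $c^*(e)=\cl(e)$.

\bigskip

\noindent{\bf Proof of Theorem \ref{thmN}, 2).}
By Lemma \ref{growth}, any front satisfies $u(R,Rv)\to1$ when $\Lambda(v)>0$. Its speed is therefore at least $\cl(e)$.

Let $c_0\geq\cl(e)$, and suppose that fronts of speed at most $c_0$ exist on a set of media which is not null. It suffices to show that $c_0$ is almost surely a barrier speed.

Let $E(\eps,B)$ be the set of $f$ admitting an entire solution $0\leq U\leq1$ that satisfies the two inequalities of Definition \ref{deffront}, with these $\eps$ and $B$, for some $c\in[0,c_0]$. This set is closed, by parabolic estimates. For each $\eps$, it has positive probability for some $B$.

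Apply the ergodic theorem for $\Z^{1+N}$. Almost surely, for large $R$, every ball of radius $\eps R$ centered in $\{|z|\leq(M+\tau)R\}$ contains a lattice point $k$ with $\tau_kf\in E(\eps,B)$. Take the ball centered at $z_1-(0,\tau Re/2)$, with $\eps$ small compared with $\tau$. Since $c_0t\leq ct$ for $t\leq0$, the function $U(\cdot-k)$ is the required barrier. $\Box$

\subsection{The upper estimate}

Fix $c>c^*(e)$, and set $\lambda=\lambda_c$ and $\chi(z)=x\cdot e-ct$. We work with a medium that has a barrier speed $c_0<c$ and a solution $\psi$ of slope $\lambda e$. For $b\in\R$, set
\[
\psi_b=e^{\lambda b}\psi=e^{-\lambda(\chi-b)+o(|z|)}.
\]
Choose $\beta\in(\lambda,2\lambda]$ and $0<\delta<\min(1/2,m/K)$ so that $\eta=2K\delta$ satisfies $H(\beta e)+\eta<c\beta$. Let $\sigma$ be given by Lemma \ref{duhamel}.

\begin{prop}\label{upper}
Let $u$ solve (\ref{eq}) for $t\geq t_0$, with $0\leq u\leq\min(1,\psi_b)$ at time $t_0$. Then, uniformly in $u$, $t_0$ and $b$,
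\[
u\leq\psi_b+e^{-\beta(\chi-b)+o(|z|+|b|)}\qquad\hbox{for } t\geq t_0.
\]
\end{prop}

\pf Set $V=\sqrt{32K}$ and $\omega=(c-c_0)/2$. Fix any $\eps>0$ with $2\eps\leq\sigma$ and $\eps(1+V)\leq\omega$. With $x^\perp=x-(x\cdot e)e$, set
\[
S(z)=|t|+|x^\perp|+|b|+B,\qquad \Gamma=\chi-b-\eps S.
\]

{\it Step 1.} Suppose that $u\leq\delta$ on $\{\Gamma\geq0\}$ up to some time $t_1$. Let $w=(u-\psi_b)_+$. Where $\psi_b<u\leq\delta$, we have $u^2\leq2\psi_b^{\beta/\lambda}+2\delta w$. Therefore, in the sense of distributions,
\[
(\L-\eta)w\leq2K\psi_b^{\beta/\lambda}+K\one_{\{\Gamma<0\}}\leq e^{-\beta\Gamma+o(|z|)}.
\]
Since $w(t_0,\cdot)=0$, Duhamel's formula and Lemma \ref{duhamel} give
\begin{equation}\label{apriori}
u\leq\psi_b+e^{-\beta\Gamma+o(|z|)}\qquad\hbox{for } t_0\leq t\leq t_1,
\end{equation}
uniformly in $u,t_0,t_1,b,B$. As $\eps$ is arbitrarily small, it remains to prove that $u\leq\delta$ on all of $\{\Gamma\geq0\}$, for some $B$ independent of $u,t_0,b$.

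{\it Step 2.} Suppose that this fails along a sequence $B\to+\infty$. On $\{\Gamma\geq0\}$ we have $|z|\leq\Gamma+CS$. Hence, for large $B$,
\[
\psi_b\leq e^{-\lambda(\Gamma+\eps S)/2}\qquad\hbox{on }\{\Gamma\geq0\}.
\]
Moreover, $u\leq e^{K(t-t_0)}\psi_b$. So there is a first time $t_1>t_0$, and a point $z_1$ at that time, with $\Gamma(z_1)\geq0$ and $u(z_1)=\delta$.

Let $R$ be the power of $2$ such that $R\leq S(z_1)<2R$. Then $R\to+\infty$ and $\psi_b(z_1)\leq e^{-\lambda\eps R/2}$. By (\ref{apriori}), $\Gamma(z_1)=o(R)$, so $|z_1|\leq MR$ for a fixed $M$. Set
\[
\rho=\min\big(1,\ 1/V,\ \lambda\eps/(4K)\big).
\]
The inequality $\delta\leq e^{K(t_1-t_0)}\psi_b(z_1)$ shows that $t_1-t_0\geq\rho R$ for large $R$.

{\it Step 3.} Choose $\tau\in(0,\delta/2)$ such that
\[
\tau/\omega<\rho,\qquad K\tau/\omega<\min(\sigma\rho,\lambda\eps/4).
\]
Set $s_0=\tau R/\omega$. Let $U$ be the barrier at $z_1$, and let $D=(u-U)_+$. Then $D(z_1)\geq\delta/2$.

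We have $\L D\leq KD$ everywhere. We have $\L D\leq\eta D$ wherever $u\leq\delta$ or $U\geq1-\delta$, because $\partial_uf\leq\mu+K\delta$ on $[0,\delta]$ and $\partial_uf\leq0$ on $[1-\delta,1]$.

Write $z=z_1+(-s,y)$, and suppose that $s_0\leq s\leq\rho R$ and $|y|\leq Vs$. If $u(z)>\delta$, then $\Gamma(z)<0\leq\Gamma(z_1)$, so that
\[
y\cdot e<-cs+\eps(1+V)s\leq-c_0s-\omega s\leq-c_0s-\tau R.
\]
Thus $U(z)\geq1-\delta$. It follows that, for $0\leq s\leq\rho R$,
\[
\L D\leq\big(\eta+K\one_{\{s\leq s_0\}}\big)D+K\one_{\{s>s_0,\ |y|>Vs\}}.
\]

We apply Duhamel's formula from time $t_1-\rho R$. At that time $D\leq u$, and $u$ is bounded by (\ref{apriori}). Using $\L\psi_b=0$, Lemma \ref{duhamel}, (\ref{gauss}) and $\eta\leq K$, we get
\[
D(z_1)\leq e^{Ks_0}\Big(e^{\eta\rho R}\psi_b(z_1)+e^{-\sigma\rho R+o(R)}\Big)+K\int_{s_0}^\infty e^{3Ks}\int_{|y|>Vs}g(s,y)\,dy\,ds.
\]
The first term tends to $0$ by the choice of $\rho$ and $\tau$. The inner integral is at most $Ce^{-V^2s/8}=Ce^{-4Ks}$, so the second term tends to $0$ as well. This contradicts $D(z_1)\geq\delta/2$. $\Box$

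\subsection{Passage to the limit}\label{limit}

\noindent{\bf Proof of Theorem \ref{thmN}, 1).}
Let $w^n$ solve $\L w=-Kw^2$ with datum $\min(1,\psi_b)$ at time $-n$. Since $\min(1,\psi_b)$ is a supersolution of this equation, $w^n$ decreases to an entire solution $\underline u\leq\min(1,\psi_b)$.

The initial value of $\psi_b-w^n$ and the function $(w^n)^2$ are both at most $\psi_b^{\beta/\lambda}$. Duhamel's formula and Lemma \ref{duhamel} therefore give
\[
\psi_b-\underline u\leq e^{-\beta(\chi-b)+o(|z|)}.
\]

The function $\underline u$ is a subsolution of (\ref{eq}). So the solutions of (\ref{eq}) that equal $\underline u$ at time $-n$ increase to an entire solution $u_b\geq\underline u$. This solution is nondecreasing in $b$. By Proposition \ref{upper},
\begin{equation}\label{tail}
|u_b-\psi_b|\leq e^{-\beta(\chi-b)+o(|z|+|b|)}.
\end{equation}
In particular, $0<u_b<1$ by the strong maximum principle.

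We claim that for every $\eps>0$ there is $B$ such that, for all $b$,
\begin{equation}\label{sharp}
\begin{array}{ll}
u_b\leq\eps&\hbox{where }\chi-b\geq\eps(|z|+|b|)+B,\\
u_b\geq1-\eps&\hbox{where }\chi-b\leq-\eps(|z|+|b|)-B.
\end{array}
\end{equation}
The first line follows from (\ref{tail}). For the second, let $z'=(t',x)$ be the point at which $\chi-b$ equals $h=\eps'(|z|+|b|)+B'$. Since $c>0$, we have $|z'|\leq C(|z|+|b|+B')$. Given $\eps'$, estimate (\ref{tail}) yields $u_b(z')\geq e^{-2\lambda h}$ if $B'$ is large. On the other hand,
\[
t-t'\geq\big(\eps(|z|+|b|)+B\big)/c.
\]
Lemma \ref{hair} thus applies if $\eps'$ is small and $B$ is large. This proves (\ref{sharp}), and $u_b$ is a front of speed $c$. $\Box$

\section{The one-dimensional case}

Let $N=1$. By Theorem \ref{thmdiff}, the two previous sections apply. By Proposition \ref{linear1d}, almost surely the fronts $u_b$ exist for all $c>c^*$ at once. Almost surely, no front is slower than $c^*$.

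\subsection{Spreading properties}

In this subsection, $R\to+\infty$ along powers of $2$.

\begin{lem}\label{spread}
Almost surely, the following holds. In the setting of Lemma \ref{growth} with $a=0$, one has $u_R(R\,\cdot)\to1$ locally uniformly in $z+\{0<x<c^*t\}$.
\end{lem}

\pf For a lattice point $z$, let $U_z$ solve (\ref{eq}) with datum $\frac12\one_{[x,x+1]}$ at time $t$. Let $X_n(z)$ be the largest integer $j$ such that $U_z(t+n,\cdot)\geq1/2$ on $[x+j,x+j+1]$. By Lemma \ref{hair} and the bound $f\leq Ku$, there are deterministic $n_0\geq1$ and $C$ such that $U_z(t+n,\cdot)\geq1/2$ on $[x,x+1]$ and $0\leq X_n\leq Cn$ for $n\geq n_0$.

By comparison,
\[
X_{n+n_0+n'}(0)\geq X_n(0)+X_{n'}\big((n+n_0,X_n(0))\big).
\]
The last term is independent of $X_n(0)$ and has the law of $X_{n'}(0)$. So $Y_n=Cn-X_{n-n_0}(0)\geq0$ satisfies $Y_{n+n'}\leq Y_n+Y'_{n'}$ for $n,n'\geq2n_0$, where $Y'_{n'}$ is an independent copy of $Y_{n'}$.

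We now follow the argument of Kesten and Hammersley \cite{Ha}. By subadditivity, $\E X_n/n$ has a limit $\bar c$. Moreover,
\[
\E Y_{2n}^2\leq4\E Y_n^2-2{\rm Var}\,Y_n,
\]
so ${\rm Var}\,Y_n/n^2$ is summable along every sequence $n=2^ij$. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{dyadic}
X_{Rs-n_0}(Rz)/R\to\bar cs\qquad\hbox{for all dyadic rational } z \hbox{ and } s>0.
\end{equation}
Lemma \ref{growth} shows that $\bar c\geq\cl$.

Let $z$ be dyadic. The open cone $\{\Lambda>0\}$ contains the positive time axis. Its translates by the points $z+s(1,\bar c)$, with $s>0$ dyadic, therefore cover $z+\{0<x<\bar ct\}$. By (\ref{dyadic}) and Lemma \ref{growth}, $U_{Rz}(R\,\cdot)\to1$ locally uniformly in this set.

Also, $U_{Rz}(R\,\cdot)\to0$ locally uniformly in $z+\{x>\bar ct>0\}$. Otherwise Lemma \ref{hair} would contradict (\ref{dyadic}) at a slightly later dyadic time.

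Now let $u_R$ and $z$ be as in the statement. By Lemma \ref{growth}, $u_R\geq U_{Rz'}$ for large $R$, for each dyadic $z'\in z+\{\Lambda>0\}$. Letting $z'\to z$ proves the lemma with $\bar c$ in place of $c^*$. In particular, no front is slower than $\bar c$, so $c^*\geq\bar c$.

Conversely, $\bar c$ is a barrier speed. By compactness, it suffices to consider points $z_1$ with $z_1/R\to z_*$. Take $z$ dyadic and very close to
\[
z_*-(2+3/\bar c)(1,\bar c)-(0,\tau/2).
\]
The two limits above show that $U_{Rz}$ is a barrier at $z_1$ for large $R$. Hence $c^*=\bar c$. $\Box$

\bigskip

\noindent{\bf Proof of Theorem \ref{thmmain}, 2).}
The first limit follows from Lemmas \ref{growth} and \ref{spread}. The second follows from Proposition \ref{upper}, used with a speed in $(c^*,c)$, since $u_0\leq\psi_b(0,\cdot)$ for large $b$. $\Box$

\subsection{The front of minimal speed}

\noindent{\bf End of the proof of Theorem \ref{thmmain}.}
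We use step data, as in \cite{KPP,N15}. Let $u^n$ have datum $\one_{\{x\leq a_n\}}$ at time $-n$, where $a_n$ is chosen by continuity so that $u^n(0,0)=1/2$. A subsequence converges to an entire solution $u^*$ with $u^*(0,0)=1/2$.

Fix $c>c^*$, with the corresponding $\chi$, $\psi_b$ and $u_b$. Apply (TP) to the linear equation satisfied by $u^n-u_b$, and let $n\to+\infty$. We find that there are no $t$, $b$ and $x<x'$ such that
\[
(u^*-u_b)(t,x)<0<(u^*-u_b)(t,x').
\]

Let $z_0$ be any point with $u^*(z_0)=1/2$. By (\ref{sharp}), there are $b_\pm=\chi(z_0)+o(|z_0|)$ such that $u_{b_-}(z_0)<1/2<u_{b_+}(z_0)$. Hence, at time $t_0$, we have $u^*\geq u_{b_-}$ for $x\leq x_0$ and $u^*\leq u_{b_+}$ for $x\geq x_0$. This has two consequences.

\begin{itemize}
\item[(a)] By (\ref{sharp}), for every $\eps$ there is $B$, independent of $z_0$, such that $u^*(t_0,x)\leq\eps$ for $x-x_0\geq\eps|z_0|+B$, and $u^*(t_0,x)\geq1-\eps$ for $x-x_0\leq-\eps|z_0|-B$.

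\item[(b)] At time $t_0$, we have $u^*\leq e^{o(|z_0|)}\psi_{b_+}$. For $x\leq x_0$ this follows from $u^*\leq1$, and for $x\geq x_0$ from (\ref{tail}) and $\beta>\lambda$. By Proposition \ref{upper}, every later point $z_1$ with $u^*(z_1)=1/2$ satisfies
\[
\chi(z_1)\leq\chi(z_0)+o(|z_0|+|z_1|).
\]
\end{itemize}

At each time $t$ there is a point $X(t)$ with $u^*(t,X(t))=1/2$. For $t\geq0$, this holds because the limits $u^*(0,-\infty)=1$ and $u^*(0,+\infty)=0$ persist. Let $t<0$. If $u^*(t,\cdot)>1/2$ everywhere, then $u^*(0,0)>1/2$. If $u^*(t,\cdot)<1/2$ everywhere, then $\sup u^*(0,\cdot)<1$. Both are false.

Apply (b) with $z_0=0$ when $t>0$, and with $z_1=0$ when $t<0$. Letting $c\downarrow c^*$, we get $\limsup X(t)/t\leq c^*$ as $t\to\pm\infty$.

Let $0<c_1<c_2<c^*$, and suppose that $X(t)/t\leq c_1$ along a sequence. If $t\to+\infty$, then (a) gives $u^*(t,c_2t)\to0$, which contradicts Lemma \ref{spread}. If $t\to-\infty$, then (a) gives $u^*(t,c_2t)\to1$. Lemma \ref{spread}, applied from these points with $R$ comparable to $|t|$, then gives $u^*(0,0)=1$, which is false.

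Thus $X(t)/t\to c^*$ as $t\to\pm\infty$. By (a), $u^*$ is a front of speed $c^*$. $\Box$

\subsection{Profile and uniqueness}

\noindent{\bf Proof of Theorem \ref{thmprofile}.}
By Proposition \ref{linear1d}, the solution $\psi$ of slope $\lambda=\lambda_c$ is measurable in $f$. By uniqueness, it satisfies
\[
\psi(z+k;f)=\psi(k;f)\,\psi(z;\tau_kf).
\]
Set $\vartheta=-\lambda^{-1}\log\psi$ and $\phi(r,z)=u_{\vartheta(z)-r}(z)$.

The construction of Section \ref{limit} uses only monotone limits. It is therefore measurable, and
\[
u_b(z+k;f)=u_{b-\vartheta(k;f)}(z;\tau_kf).
\]
This gives 1) and 2). Statement 3) follows from monotonicity in $b$, from (\ref{sharp}) as $b\to+\infty$, and from (\ref{tail}) as $b\to-\infty$.

To prove 4), let $u$ be any front of speed $c$. We first show that
\begin{equation}\label{decay}
\log u\leq-\lambda\chi+o(|z|).
\end{equation}
Otherwise there are $\eps>0$ and points $z_R$, with $R=|z_R|\to+\infty$ and $z_R/R\to z$, to which Lemma \ref{growth} applies with $a=\eps-\lambda\chi(z)\leq0$.

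Let $v$ realize the maximum defining $H(\lambda)$. Then $\Lambda(v)=\lambda(c-v)$. Also $v<c$, because
\[
H(\lambda)+(\beta-\lambda)v\leq H(\beta)<c\beta.
\]
Choose $s>0$ so that $z'=z+s(1,v)$ satisfies $\chi(z')=\eps/(2\lambda)$. Then $a+\Lambda(z'-z)=\eps/2$, so $u(Rz')\to1$. Since $\chi(z')>0$, this contradicts Definition \ref{deffront}, and (\ref{decay}) is proved.

Next, set
\[
\Psi(z)=u(z)+\int_{t'<t}G(z',z)\,\big(\mu(z')u(z')-f(z',u(z'))\big)\,dz'.
\]
We have $0\leq\mu u-f\leq Ku^{\beta/\lambda}$. By (\ref{decay}) and Lemma \ref{duhamel},
\[
0\leq\Psi-u\leq e^{-\beta\chi+o(|z|)},
\]
and the same holds with $\beta$ replaced by any number in $(\lambda,\beta]$. Hence $\Psi$ is a positive entire solution of $\L\Psi=0$ with $\log\Psi\leq-\lambda\chi+o(|z|)$. By Proposition \ref{linear1d}, $\Psi=\psi_b$ for some $b$.

By (\ref{tail}), the function $D=|u-u_b|$ is at most $e^{-\beta\chi+o(|z|)}$. Since $\partial_uf\leq\mu$, we have $\L D\leq0$. So $D(z)\leq\int G(z',z)D(z')\,dx'$ for every $t'<t$. By Lemma \ref{duhamel}, the right-hand side tends to $0$ as $t'\to-\infty$. Therefore $u=u_b$. $\Box$

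\begin{thebibliography}{99}

\bibitem{Al} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. {\em Ann. Probab.}, 25, 1997.

\bibitem{ACS} S.~Armstrong, P.~Cardaliaguet, and P.~Souganidis. Error estimates and convergence rates for the stochastic homogenization of Hamilton--Jacobi equations. {\em J. Amer. Math. Soc.}, 27, 2014.

\bibitem{Ar} D.~G. Aronson. Non-negative solutions of linear parabolic equations. {\em Ann. Scuola Norm. Sup. Pisa}, 22, 1968.

\bibitem{AW} D.~G. Aronson and H.~F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. {\em Adv. Math.}, 30, 1978.

\bibitem{BD} Y.~Bakhtin and D.~Dow. Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments. arXiv:2305.17276.

\bibitem{BL} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. {\em Comm. Pure Appl. Math.}, 72, 2019.

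\bibitem{BH02} H.~Berestycki and F.~Hamel. Front propagation in periodic excitable media. {\em Comm. Pure Appl. Math.}, 55, 2002.

\bibitem{BH12} H.~Berestycki and F.~Hamel. Generalized transition waves and their properties. {\em Comm. Pure Appl. Math.}, 65, 2012.

\bibitem{CS} P.~Cardaliaguet and P.~Souganidis. On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations. {\em C. R. Math.}, 355, 2017.

\bibitem{CDS} J.~\v Cern\'y, A.~Drewitz, and L.~Schmitz. (Un-)bounded transition fronts for the parabolic Anderson model and the randomized F-KPP equation. {\em Ann. Appl. Probab.}, 33, 2023.

\bibitem{DH} M.~Damron and J.~Hanson. Busemann functions and infinite geodesics in two-dimensional first-passage percolation. {\em Comm. Math. Phys.}, 325, 2014.

\bibitem{DDGLR} T.~D. Drivas, A.~Dunlap, C.~Graham, J.~La, and L.~Ryzhik. Invariant measures for stochastic conservation laws on the line. arXiv:2201.12641.

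\bibitem{DGR} A.~Dunlap, C.~Graham, and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. {\em Comm. Math. Phys.}, 382, 2021.

\bibitem{FYZ} J.~Fang, X.~Yu, and X.-Q. Zhao. Traveling waves and spreading speeds for time-space periodic monotone systems. {\em J. Funct. Anal.}, 272, 2017.

\bibitem{Ha} J.~M. Hammersley. Postulates for subadditive processes. {\em Ann. Probab.}, 2, 1974.

\bibitem{JR} C.~Janjigian and F.~Rassoul-Agha. Busemann functions and Gibbs measures in directed polymer models on $\Z^2$. {\em Ann. Probab.}, 48, 2020.

\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha, and T.~Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

\bibitem{KM} S.~Karlin and J.~McGregor. Coincidence probabilities. {\em Pacific J. Math.}, 9, 1959.

\bibitem{KPP} A.~N. Kolmogorov, I.~G. Petrovsky, and N.~S. Piskunov. \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique. {\em Bull. Univ. \'Etat Moscou}, 1937.

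\bibitem{KV} E.~Kosygina and S.~R.~S. Varadhan. Homogenization of Hamilton--Jacobi--Bellman equations with respect to time-space shifts in a stationary ergodic medium. {\em Comm. Pure Appl. Math.}, 61, 2008.

\bibitem{LXZZ} X.~Liang, L.~Xu, Q.~Zhou, and T.~Zhou. An upper bound for the mean speed of transition fronts and unbounded front widths for Fisher KPP equations in almost periodic media. arXiv:2609.30760.

\bibitem{N09} G.~Nadin. Traveling fronts in space-time periodic media. {\em J. Math. Pures Appl.}, 92, 2009. arXiv:1609.01431.

\bibitem{N15} G.~Nadin. Critical travelling waves for general heterogeneous one-dimensional reaction-diffusion equations. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32, 2015.

\bibitem{NR12} G.~Nadin and L.~Rossi. Propagation phenomena for time heterogeneous KPP reaction-diffusion equations. {\em J. Math. Pures Appl.}, 98, 2012.

\bibitem{NR15} G.~Nadin and L.~Rossi. Transition waves for Fisher--KPP equations with general time-heterogeneous and space-periodic coefficients. {\em Anal. PDE}, 8, 2015.

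\bibitem{NR17} G.~Nadin and L.~Rossi. Generalized transition fronts for one-dimensional almost periodic Fisher--KPP equations. {\em Arch. Ration. Mech. Anal.}, 223, 2017.

\bibitem{NRRZ} J.~Nolen, J.-M. Roquejoffre, L.~Ryzhik, and A.~Zlato\v s. Existence and non-existence of Fisher--KPP transition fronts. {\em Arch. Ration. Mech. Anal.}, 203, 2012.

\bibitem{NRX} J.~Nolen, M.~Rudd, and J.~Xin. Existence of KPP fronts in spatially-temporally periodic advection and variational principle for propagation speeds. {\em Dyn. Partial Differ. Equ.}, 2, 2005.

\bibitem{NoRy} J.~Nolen and L.~Ryzhik. Traveling waves in a one-dimensional heterogeneous medium. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26, 2009.

\bibitem{NX} J.~Nolen and J.~Xin. Asymptotic spreading of KPP reactive fronts in incompressible space-time random flows. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26, 2009.

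\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.

\bibitem{Shen} W.~Shen. Traveling waves in diffusive random media. {\em J. Dynam. Differential Equations}, 16, 2004.

\bibitem{W} H.~F. Weinberger. On spreading speeds and traveling waves for growth and migration models in a periodic habitat. {\em J. Math. Biol.}, 45, 2002.

\bibitem{ZZ} Y.~P. Zhang and A.~Zlato\v s. Homogenization for space-time-dependent KPP reaction-diffusion equations and G-equations. {\em Calc. Var. Partial Differential Equations}, 62, 2023.

\bibitem{Z} A.~Zlato\v s. Transition fronts in inhomogeneous Fisher--KPP reaction-diffusion equations. {\em J. Math. Pures Appl.}, 98, 2012.

\end{thebibliography}

\end{document}
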